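\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Hilb}{\mathbf{Hilb}}
\newcommand{\KSub}{\mathrm{KSub}}
\newcommand{\Cqs}{C_{qs}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\sai}[1]{[\,#1\,]}
\newcommand{\A}{\mathcal{A}}

\title{Tensor Products, Quantum Correlations and Analytic Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the logic of compound systems in the dagger kernel category of Hilbert spaces. It shows that the set of correlations produced by states on a tensor product of two Hilbert spaces is not a Borel set. For fixed numbers of measurements and outcomes, it is $\Sigma^1_1$-complete to decide whether such a correlation satisfies given linear equations, and the membership problem for rational correlations is not hyperarithmetical. The valid equations involving kernels, sums and tensors form a $\Pi^1_1$-hard set. Hence neither the probabilistic nor the equational logic of compound quantum systems has an effective axiomatisation.
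\end{abstract}

\section{Introduction}

Dagger kernel categories~\cite{HJ} provide a categorical setting for quantum logic. Jacobs~\cite{Jacobs} relates them to orthomodular lattices and Foulis semigroups, and closes by asking for tensors with which to build logics of compound systems. Behind this lies a more basic question, independent of the way such a tensor is constructed: can there be a calculus that derives exactly what is true of compound systems in the category $\Hilb$ of Hilbert spaces? This paper gives a negative answer.

Statements about a compound system come in two kinds. Some are equations between maps. Others concern the joint probabilities of propositions about the two components. The joint probabilities arising from states on a tensor product $H_A\otimes H_B$, with no restriction on dimensions, form a convex subset $\Cqs$ of a finite-dimensional space, going back to Tsirelson~\cite{Tsirelson}. We prove three results.
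\begin{enumerate}[(1)]
\item For all sufficiently large numbers of measurements and outcomes, $\Cqs$ is not a Borel set.
\item For the same fixed numbers:
\begin{enumerate}[$\bullet$]
\item deciding whether a system of rational linear equations has a solution in $\Cqs$ is $\Sigma^1_1$-complete;
\item the set of rational points of $\Cqs$ is not hyperarithmetical.
\end{enumerate}
\item The set of equations that hold in $\Hilb$, in the language of kernels, daggers, sums, differences and tensors, is $\Pi^1_1$-hard.
\end{enumerate}
The first two follow from Theorem~\ref{MainThm}, which represents every effectively analytic subset of $[0,1]$ by linear sections of $\Cqs$.

The set $\Cqs$ is the second in a chain $C_q\subseteq\Cqs\subseteq C_{qa}\subseteq C_{qc}$. The other three consist of the finite-dimensional correlations, their limits, and the correlations of commuting operators. The inclusions are strict, by \cite{CS}, \cite{Slofstra} and \cite{JNVWY} respectively. Undecidability results for these sets appear in~\cite{Slofstra,JNVWY}, for fixed sizes in~\cite{FMS}, and with $\Pi^0_2$-completeness in~\cite{MNY}. They all stay within the arithmetical hierarchy. Moreover, $C_q$ is $\sigma$-compact and $C_{qa}$, $C_{qc}$ are compact. To our knowledge, no lower bound beyond the arithmetical or the Borel hierarchy was known for $\Cqs$.

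On the equational side there are positive results for finite-dimensional spaces. Without kernels, the axioms of dagger compact closed categories are complete~\cite{Selinger}. Without tensors, the equations of the subspace lattices are decidable~\cite{Herrmann}. The closest negative result is that of Fritz~\cite{Fritz}, who showed that implications between equations for closed subspaces of Hilbert spaces are undecidable.

The idea behind~(1) and~(2) is to lay out a computation along the Schmidt coefficients of a state. At its $k$-th success the computation pays out probability $2^{-k}$. It can do so after an arbitrarily long delay, by spreading the payment over many small coefficients. One linear equation then says that all payments are made, that is, that there are infinitely many successes. Several ingredients come from elsewhere.
\begin{enumerate}[$\bullet$]
\item Ratios of Schmidt coefficients are fixed by a Bell inequality of the family in~\cite{AMP}, via sums of squares as in~\cite{BP}. Coladangelo and Stark~\cite{CS} used such inequalities to force an infinite geometric sequence of coefficients.
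\item Linear relations between projections are imposed through perfect agreement, as in~\cite{DPP}.
\item Simulating machines by piecewise linear maps is classical~\cite{Moore}, as is the use of recurrence to reach $\Sigma^1_1$, see~\cite{HPS}.
\end{enumerate}

Section~\ref{PrelimSec} recalls correlations and counter machines. Section~\ref{SpecSec} turns certain systems of operator equations into linear equations on correlations. Section~\ref{MachineSec} encodes machines by such systems, and Section~\ref{MainSec} derives~(1) and~(2). Section~\ref{EqSec} proves~(3), and Section~\ref{ConclSec} lists some remaining questions.

\section{Compound systems}\label{PrelimSec}

Hilbert spaces are complex and maps are bounded. We identify the orthomodular lattice $\KSub(H)$ of kernel subobjects with the lattice of projections on $H$. A \emph{reflection} is a self-adjoint unitary.

\begin{defi}
A \emph{scenario} gives each of two parties, Alice and Bob, a finite set of questions, each with a finite set of answers. A \emph{strategy} consists of Hilbert spaces $H_A,H_B$, a non-zero vector $\psi\in H_A\otimes H_B$, and projections $E^q_\alpha\in\KSub(H_A)$ and $F^{q'}_\beta\in\KSub(H_B)$ with $\sum_\alpha E^q_\alpha=1$ and $\sum_\beta F^{q'}_\beta=1$ for all questions $q,q'$. Writing $\ex{a}=\langle\psi,a\psi\rangle$, its \emph{table} is
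$$p(\alpha,\beta\mid q,q')=\ex{E^q_\alpha\otimes F^{q'}_\beta}.$$
The set of tables with $\|\psi\|=1$ is written $\Cqs$. We write $\Cqs(n,m)$ when each party has $n$ questions with $m$ answers.
\end{defi}

Tables form a convex cone, via direct sums of strategies. If $a$ is a linear combination of Alice's projections and $b$ of Bob's, then $\ex{a\otimes b}$ is a linear function of the table.

An \emph{event} is a sum of projections belonging to one question. Events $E$ of Alice and $F$ of Bob \emph{agree} if
$$\ex{E\otimes(1-F)}=0=\ex{(1-E)\otimes F}.$$
These two linear equations are equivalent to $(E\otimes1)\psi=(1\otimes F)\psi$.

We may regard $\psi$ as a Hilbert--Schmidt map $\Psi\colon\overline{H_B}\to H_A$, so that $(a\otimes b)\psi$ corresponds to $a\Psi b^{T}$. The \emph{density} of $\psi$ is the trace class operator $\rho=\Psi\Psi^\dag$. Its \emph{support} is the closure of the range of $\Psi$, which equals $(\ker\rho)^\perp$.

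\begin{lem}\label{SupportLem}
Let $\psi$ have density $\rho$ and support $H$.
\begin{enumerate}[(1)]
\item $(a\otimes1)\psi=0$ iff $a$ vanishes on $H$.
\item If $(a\otimes1)\psi=(1\otimes b)\psi$, then $aH\subseteq H$. If moreover $b=b^\dag$, then $a\rho=\rho a^\dag$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point says that $a\Psi=0$ iff $a$ vanishes on the range of $\Psi$. In the second we have $a\Psi=\Psi b^T$, which gives the invariance. If $b=b^\dag$, then $a\rho=\Psi b^T\Psi^\dag$ is self-adjoint.
\end{proof}

\subsection{Analytic sets and counter machines}

The notation $\Sigma^1_1$ always refers to the effective (lightface) class, see~\cite{Moschovakis}. For a finite alphabet $\Gamma$, a set $\mathcal L\subseteq\Gamma^\omega$ is $\Sigma^1_1$ if there is a decidable relation $R$ with
$$c\in\mathcal L\iff\exists\,n_1,n_2,\ldots\in\mathbb N\ \ \forall k.\ R(c_1\ldots c_k,\ n_1\ldots n_k).$$
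A set of numbers is \emph{hyperarithmetical} if it and its complement are $\Sigma^1_1$. Hyperarithmetical sets include the arithmetical ones and are closed under number quantifiers. No $\Sigma^1_1$-complete set is among them.

A (non-deterministic) \emph{counter machine} has finitely many counters, initially zero, and finitely many states, with initial state $s_0$. It has finitely many instructions, each with a source and a target state. An instruction does one of the following:
\begin{enumerate}[$\bullet$]
\item increment a counter;
\item decrement a counter, which is blocked if the counter is zero;
\item test a counter, which is blocked if the counter is non-zero;
\item skip;
\item emit a letter of $\Gamma$.
\end{enumerate}
A computation is \emph{recurring} if it emits infinitely many letters. By adding skips we shall assume that the target of an instruction is neither $s_0$ nor its own source, and that each state other than $s_0$ lies on a loop of two skips.

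\begin{lem}\label{CounterLem}
From an index of a $\Sigma^1_1$ set $\mathcal L\subseteq\Gamma^\omega$ one can compute a counter machine whose recurring computations emit precisely the words in $\mathcal L$. In particular, the existence of a recurring computation is $\Sigma^1_1$-hard.
\end{lem}

\begin{proof}
In round $k$ the machine guesses $c_k$, and guesses $n_k$ by a loop of increments. It then decides $R(c_1\ldots c_k,n_1\ldots n_k)$, which counter machines can do~\cite{Minsky}. It blocks if the answer is negative, and otherwise emits $c_k$ and starts the next round. The last claim holds because non-emptiness of $\mathcal L$ is $\Sigma^1_1$-complete.
\end{proof}

\section{Correlations and specifications}\label{SpecSec}

This section introduces a small language of operator equations and translates it into linear equations on tables.

\begin{defi}\label{SpecDef}
A \emph{specification} consists of finitely many variables, finitely many equations $\sum_ic_iP_i=c\cdot1$ between them, with rational coefficients, and finitely many \emph{links}. A link is a list of variables $(G,T;P_1,\ldots,P_m)$ with $m\geq1$.

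A \emph{model} consists of a Hilbert space $H\neq0$, an injective positive trace class operator $\rho$ on $H$, and for each variable a projection that commutes with $\rho$. The equations must hold. For each link we must have $GT=0$, and there must be a map $v$ such that
$$v^\dag v=G,\qquad vv^\dag=T,\qquad \rho v=\tfrac12v\rho,\qquad v+v^\dag\text{ commutes with }P_1,\ldots,P_m.$$
\end{defi}

An inequality $P\leq G$, for $G$ a projection, can be expressed as $P+P'=G$ with a new variable $P'$. Links are handled by the next lemma, in which we omit tensor symbols between Alice's and Bob's operators.

\begin{lem}\label{BellLem}
Let $Z,X$ be reflections on $H_A$ and $B_+,B_-$ reflections on $H_B$. Put $D=\frac12(B_++B_-)$ and $Y=\frac12(B_+-B_-)$. Let $\varphi\in H_A\otimes H_B$ have density $\rho'$ and support $H'$, and suppose that
$$\langle\varphi,(54\,XY+12\,Z+63\,ZD)\varphi\rangle=85\,\|\varphi\|^2.$$
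Then $H'$ is invariant under $Z$ and $X$, we have $ZX=-XZ$ on $H'$, and $X$ commutes with $(3-Z)\rho'$. Moreover, the restriction of $X$ to $H'$ is determined by $Z$, $B_\pm$ and $\varphi$.
\end{lem}

\begin{proof}
Put $c=\frac79$, $k=\frac23$, $l=\frac29$ and $\gamma=k/c=\frac67$, and consider:
$$R_1=D-cZ,\qquad R_2=XY+\gamma ZD+lZ-2k,\qquad R_3=XZY+\gamma D-l.$$
We compute:
$$\begin{array}{rcl}
R_1^\dag R_1&=&D^2-2cZD+c^2\\[2pt]
R_2^\dag R_2&=&Y^2+\gamma^2D^2+l^2+\gamma(XZYD+ZXDY)+l(XZ+ZX)Y+2\gamma lD\\
&&\quad{}+4k^2-4k(XY+\gamma ZD+lZ)\\[2pt]
R_3^\dag R_3&=&Y^2+\gamma^2D^2+l^2+\gamma(ZXYD+XZDY)-l(XZ+ZX)Y-2\gamma lD.
\end{array}$$
Since $D^2+Y^2=1$ and $DY+YD=0$, this gives:
$$\begin{array}{rcl}
2(1-\gamma^2)R_1^\dag R_1+R_2^\dag R_2+R_3^\dag R_3
&=&2(1+l^2+k^2+c^2)-4kXY-4klZ-4cZD\\[2pt]
&=&\frac4{81}\,(85-54\,XY-12\,Z-63\,ZD).
\end{array}$$
As $\gamma<1$, the assumption yields $R_1\varphi=R_2\varphi=R_3\varphi=0$. With $\kappa=k-lZ=\frac29(3-Z)$ these equations become:
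$$D\varphi=cZ\varphi,\qquad Y\varphi=X\kappa\varphi,\qquad XZY\varphi=-Z\kappa\varphi.$$
We now apply Lemma~\ref{SupportLem}. By the first equation, $Z$ preserves $H'$ and commutes with $\rho'$, so $\kappa$ is a bijection of $H'$. By the second, $X$ preserves $H'$, is determined on $H'$, and satisfies $X\kappa\rho'=\rho'\kappa X$. Substituting the second equation into the third gives $(ZX+XZ)\kappa\varphi=0$, so that $ZX+XZ$ vanishes on $H'$.
\end{proof}

\begin{prop}\label{SpecProp}
For each specification there is a scenario, in which Alice has a yes/no question for each variable $P$, and a finite system of homogeneous rational linear equations on tables, with the following properties.
\begin{enumerate}[(1)]
\item For each table satisfying the equations there is a model with $\tr(\rho P)=\ex{P\otimes1}$ for all variables $P$.
\item Each model yields a table satisfying the equations, with $\ex{P\otimes1}=\tr(\rho P)$ for all variables $P$.
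\end{enumerate}
\end{prop}

\begin{proof}
Both parties get a yes/no question for each variable. We write $P$ and $\tilde P$ for Alice's and Bob's answer `yes', and require that these agree. For each equation $\sum c_iP_i=c\cdot 1$ we require
\begin{equation}\label{LinEq}
\textstyle\big\langle(\sum c_iP_i-c)\otimes(\sum c_i\tilde P_i-c)\big\rangle=0.
\end{equation}

For each link $(G,T;P_1,\ldots,P_m)$, Alice gets a question $Z$ and Bob gets questions $B_+$ and $B_-$, all with answers in $\{1,-1,0\}$. For each $i\leq m$, Alice also gets a question whose answer is a pair, consisting of a value $X_i\in\{1,-1,0\}$ and a bit. We write $Z,X_i,B_\pm$ also for the corresponding self-adjoint operators, and form $D,Y$ as in Lemma~\ref{BellLem}. The requirements are:
\begin{enumerate}[$\bullet$]
\item the events $Z=1$ and $Z=-1$ agree with $\tilde G$ and $\tilde T$ respectively;
\item the bit that comes with $X_i$ agrees with $\tilde P_i$;
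\item each of the events $Z\neq0$, $X_i\neq0$ agrees with each of $B_+\neq0$, $B_-\neq0$;
\item $\ex{54\,X_i\otimes Y+12\,Z\otimes1+63\,Z\otimes D}=85\,\ex{Z^2\otimes1}$.
\end{enumerate}

For~(1), take a strategy whose table satisfies all this, with density $\rho$ and support $H$. By Lemma~\ref{SupportLem}, an event of Alice that agrees with an event of Bob commutes with $\rho$, and thus restricts to $H$. Two events of Alice that agree with the same event of Bob coincide on $H$. The left-hand side of~(\ref{LinEq}) equals $\|((\sum c_iP_i-c)\otimes1)\psi\|^2$, so the equations of the specification hold on $H$.

Consider a link. On $H$ we have $GT=0$, $Z=G-T$ and $X_i^2=G+T$. Put
$$\varphi=(Z^2\otimes1)\psi=(X_i^2\otimes1)\psi=(1\otimes B_\pm^2)\psi.$$
This vector has support $H'=(G+T)H$ and density $\rho(G+T)$. Turn $Z,X_i,B_\pm$ into reflections by relabelling the answer $0$ as $1$. Each reflection acts on $\varphi$ as the original operator acts on $\psi$. Hence the last requirement is the hypothesis of Lemma~\ref{BellLem}.

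It follows that all the $X_i$ restrict to one and the same reflection $X$ of $H'$, which interchanges $GH$ and $TH$. They vanish on the rest of $H$. Put $v=XG$. Since $X$ commutes with $(3-Z)\rho$ on $H'$ we get $4\rho v=2v\rho$. Finally, $X_i$ commutes with the bit in its own question, and this bit equals $P_i$ on $H$. Thus $v+v^\dag$ commutes with each $P_i$.

For~(2), take $H_A=H$, $H_B=\overline H$ and $\Psi=\rho^{1/2}$, so that $\ex{a\otimes b^T}=\tr(a\rho^{1/2}b\rho^{1/2})$. We suppress the transposes on Bob's side. Both parties use the projections of the model. For a link they use
$$Z=G-T,\qquad X_i=X=v+v^\dag,\qquad B_\pm=\tfrac19\big(7Z\pm4\sqrt2\,X\big),$$
with $P_i$ as the bit. As $Z$ and $X$ anticommute, $B_\pm^2=G+T$. All agreements and the equations~(\ref{LinEq}) hold, since the events involved commute with $\rho$. With $g=\tr(\rho G)$ we find:
$$\ex{Z^2\otimes1}=\tfrac32g,\qquad\ex{Z\otimes1}=\tfrac12g,\qquad\ex{Z\otimes D}=\tfrac76g,\qquad\ex{X\otimes Y}=\tfrac89g.$$
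Indeed, $48+6+\frac{147}2=85\cdot\frac32$.
\end{proof}

\section{Specifications and machines}\label{MachineSec}

We next describe machines whose computations are trees. They will correspond closely to specifications.

\begin{defi}
A \emph{branching machine} has finitely many states, with initial state $s_0$, a number $d\geq1$ of registers, a rational initial vector $x^0\in[-1,1]^d$, and finitely many \emph{rules}. A rule $\omega$ has a source state and a finite, possibly empty, set of \emph{branches}. A branch $e$ belongs to one rule $\omega(e)$. It has a rational $d\times d$ matrix $M_e$ and a target state, which differs from $s_0$ and from the source of $\omega(e)$.

A \emph{run} is a rooted tree whose nodes are labelled by pairs $(\omega,x)$ with $x\in[-1,1]^d$. The \emph{state} of such a node is the source of $\omega$. The root has state $s_0$ and vector $x^0$. A node $(\omega,x)$ has exactly one child for each branch $e$ of $\omega$. This child has the target of $e$ as state and $M_ex$ as vector.

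A node at depth $n$ has \emph{weight} $2^{-n}$. We write $w(s)$ for the total weight of the nodes in state $s$. A run is \emph{summable} if all $w(s)$ are finite.
\end{defi}

The condition that vectors stay in the cube restricts which rules can be used. This is how the machine performs tests.

\subsection{From branching machines to specifications}

Fix a branching machine. Its specification has a variable $G_\omega$ for each rule and $T_e$ for each branch. We abbreviate by $G_s$ the sum of the $G_\omega$ with source $s$. For each register $j$ there are further variables, occurring in the combinations:
$$\begin{array}{rcll}
x_{\omega,j}&=&P_{\omega,j}+P'_{\omega,j}-G_\omega&\quad\text{with }P_{\omega,j},P'_{\omega,j}\leq G_\omega\\
y_{e,j}&=&Q_{e,j}+Q'_{e,j}-T_e&\quad\text{with }Q_{e,j},Q'_{e,j}\leq T_e\\
z_{e,j}&=&R_{e,j}+R'_{e,j}-G_{\omega(e)}-T_e.
\end{array}$$
There is one more variable $P_0\leq G_{s_0}$. Below, $\omega$ ranges over the rules with source $s$ and $e$ over the branches with target $s$, except in the first and last equation, which concern all rules and all branches.
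$$\begin{array}{rclrcll}
\sum_\omega G_\omega&=&1\\[2pt]
\sum_eT_e&=&G_s,&\qquad\sum_\omega x_{\omega,j}&=&\sum_ey_{e,j}&\quad(s\neq s_0)\\[2pt]
&&&\sum_\omega x_{\omega,j}&=&x^0_j\,(2P_0-G_{s_0})&\quad(s=s_0)\\[2pt]
&&&z_{e,j}&=&y_{e,j}+\sum_i(M_e)_{ji}\,x_{\omega(e),i}.
\end{array}$$
Finally, each branch $e$ has a link from $G_{\omega(e)}$ to $T_e$, whose remaining variables are all the $R_{e,j}$ and $R'_{e,j}$.

\begin{lem}\label{ForestLem}
For each model of this specification there is a non-empty countable family of runs, with weight functions $w_i$, and numbers $\lambda_i>0$, such that $\tr(\rho G_s)=\sum_i\lambda_iw_i(s)$ for every state $s$.
\end{lem}

\begin{proof}
Projections whose sum is a projection are mutually orthogonal. This applies to the $G_\omega$, and to the $T_e$. Let $x_j$ be the sum of the $x_{\omega,j}$ over all rules. It is a self-adjoint contraction that commutes with $\rho$ and with each $G_\omega$. Let $v_e$ be the map provided by the link of $e$. Since $v_e+v_e^\dag$ commutes with $z_{e,j}$ we have:
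\begin{equation}\label{InterEq}
\textstyle x_jv_e=y_{e,j}v_e=z_{e,j}v_e=v_ez_{e,j}G_{\omega(e)}=v_e\sum_i(M_e)_{ji}\,x_i.
\end{equation}

The space $H$ is the sum of the finite-dimensional eigenspaces $H_\lambda$ of $\rho$, for $\lambda>0$. The map $v_e$ sends $G_{\omega(e)}H_{2\lambda}$ unitarily onto $T_eH_\lambda$. Hence, for $s\neq s_0$,
\begin{equation}\label{SplitEq}
G_sH_\lambda=\bigoplus_{e\text{ with target }s}v_e\,G_{\omega(e)}H_{2\lambda}.
\end{equation}
We claim that each $G_\omega H_\lambda$ is spanned by joint eigenvectors of $x_1,\ldots,x_d$. Only finitely many eigenvalues exceed $\lambda$, so we may assume this for $2\lambda$. Then $G_sH_\lambda$ is spanned by joint eigenvectors for $s\neq s_0$, by~(\ref{InterEq}) and~(\ref{SplitEq}). The same holds for $s_0$, where the equation involving $P_0$ shows that the joint eigenvalues are $\pm x^0$. The claim follows because $G_\omega$ commutes with the $x_j$.

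Let $N(\lambda,\omega,x)$ be the dimension of the joint eigenspace for $x\in[-1,1]^d$ in $G_\omega H_\lambda$. Create this many nodes with label $(\omega,x)$ and mass $\lambda$. By~(\ref{InterEq}) and~(\ref{SplitEq}), for each $\lambda$, $x$ and $s\neq s_0$ the following two finite sets have the same size:
\begin{enumerate}[$\bullet$]
\item the nodes with mass $\lambda$, state $s$ and vector $x$;
\item the pairs of a node $(\omega,x')$ of mass $2\lambda$ and a branch $e$ of $\omega$ with target $s$ and $M_ex'=x$.
\end{enumerate}
Choose bijections and use them to assign children to nodes. Every node not in state $s_0$ then has a parent of twice its mass. Masses are bounded, so every node descends from a node in state $s_0$. We thus obtain a forest. Each of its trees is a run, after negating all its vectors if the root carries $-x^0$. Take for $\lambda_i$ the masses of the roots.
\end{proof}

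For the converse we also keep track of the whole table. The \emph{type} of a node is its rule, together with the branch that leads to it, if there is one.

\begin{lem}\label{RunLem}
Each summable run yields a table that satisfies the equations of Proposition~\ref{SpecProp} and has $\ex{G_s\otimes1}=w(s)$. This table is of the form
\begin{equation}\label{TableEq}
\sum_{\text{nodes}}2^{-\mathrm{depth}}\,\Phi_{\mathrm{type}}(x),
\end{equation}
where the $\Phi_{\mathrm{type}}$ are vectors of rational polynomials that depend only on the machine.
\end{lem}

\begin{proof}
Choose pairwise anticommuting reflections on some $\mathbb C^N$: one called $\sigma_0$, and one called $\sigma_\iota$ for each of the pairs of variables $\iota=(P,P')$, $(Q,Q')$, $(R,R')$. Let $H$ be the sum of one copy of $\mathbb C^N$ for each node, with $\rho=2^{-n}/N$ on a node of depth $n$.

Let $G_\omega$ project onto the nodes with rule $\omega$, and $T_e$ onto the nodes reached through $e$. Let $v_e$ move each node with rule $\omega(e)$ identically to its child through $e$. Let $P_0$ be $\frac12(1+\sigma_0)$ on the root and zero elsewhere. On a node with vector $x$, the two projections of a pair $\iota$ are either both zero, or are
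$$\tfrac12\big(1+f\sigma_0\pm\sqrt{1-f^2}\,\sigma_\iota\big),$$
with sum $1+f\sigma_0$. The non-zero cases are as follows.
\begin{enumerate}[$\bullet$]
\item For $P_{\omega,j},P'_{\omega,j}$ on nodes with rule $\omega$, take $f=x_j$.
\item For $Q_{e,j},Q'_{e,j}$ and $R_{e,j},R'_{e,j}$ on nodes reached through $e$, take $f=x_j$.
\item For $R_{e,j},R'_{e,j}$ on nodes with rule $\omega(e)$, take $f=(M_ex)_j$.
\end{enumerate}
The equations of the specification hold node by node. The projections $R_{e,j},R'_{e,j}$ are the same on a node and on its child through $e$, so they commute with $X_e=v_e+v_e^\dag$. Hence we have a model, with $\tr(\rho G_s)=w(s)$.

The entries of the table from Proposition~\ref{SpecProp}~(2) are the numbers $\tr(E\rho^{1/2}F\rho^{1/2})$, for answers $E$ of Alice and $F$ of Bob. Split $E=E_0+E_1$ and $F=F_0+F_1$ into the parts that are diagonal and off-diagonal with respect to the nodes. Mixed terms have trace zero.

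The diagonal parts contribute $\tr(\rho E_0F_0)$. On each node, $E_0$ and $F_0$ are rational combinations of $1$ and variables, with coefficients depending on the type only. The normalised trace of a variable, or of a product of two variables, is a rational polynomial in $x$. Indeed, a square root survives only when it is multiplied by itself.

If non-zero, the off-diagonal parts are $E_1=\pm\frac12X_eP$ and $F_1=\pm\frac{2\sqrt2}9X_{e'}$, where $P$ is a variable in the link of $e$ or its complement. They contribute $0$ if $e\neq e'$, and $\pm\frac29\tr(\rho G_{\omega(e)}P)$ if $e=e'$. This is again of the form~(\ref{TableEq}).
\end{proof}

\subsection{From counter machines to branching machines}\label{PaySubsec}

Given a counter machine, we build a branching machine that follows its computation and pays for each emitted letter. The registers are:
\begin{enumerate}[$\bullet$]
\item a register $u$, which always holds $1$;
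\item for each counter a register $x_j$, which holds $2^{-n}$ when the counter holds $n$;
\item a \emph{delay} register $h$, initially $1$;
\item a \emph{test} register, initially $0$, and set to $0$ on every branch unless stated otherwise.
\end{enumerate}
Other registers are left unchanged unless stated otherwise.

Each instruction becomes a rule with a \emph{main} branch to its target. An increment halves $x_j$. A decrement doubles $x_j$, which stays in the cube iff the counter is non-zero. A test puts $2u-x_j$ in the test register, which stays in the cube iff the counter is zero. Every instruction that does not emit also halves $h$.

An instruction emitting $c\in\Gamma$ has a second branch, to a new state $\pi_c$. This branch sets all registers other than $u$ and $h$ to zero. There are two further new states $\pi'_c$ and $\ell_c$, and four new rules:
\begin{enumerate}[$\bullet$]
\item from $\pi_c$, with one branch to $\pi'_c$ that doubles $h$;
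\item from $\pi'_c$, with eight branches to $\pi_c$;
\item from $\pi_c$, with one branch to $\ell_c$ that puts $2u-h$ in the test register;
\item from $\ell_c$, with no branches.
\end{enumerate}
We call the subtree that starts with such a second branch a \emph{payment}.

\begin{lem}\label{PayLem}
The runs of this branching machine correspond bijectively to the infinite computations of the counter machine, and are all summable. If the computation emits the finite or infinite word $c_1c_2\ldots$, then
$$2\,w(\ell_c)=\sum_{k\,:\,c_k=c}2^{-k}.$$
In particular, $2\sum_cw(\ell_c)\leq1$, with equality iff the computation is recurring.
\end{lem}

\begin{proof}
The main branches of a run form an infinite path, which is a computation. Payments involve no choice: in $\pi_c$ only the first rule is possible when $h<1$, and only the other one when $h=1$.

Suppose the $k$-th letter is emitted by the main node at depth $n$. There $h=2^{-m}$ with $m=n-k+1$, and the payment starts with weight $2^{-n-1}=2^{-k-m}$. A round from $\pi_c$ to $\pi_c$ doubles $h$ and multiplies the total weight by $\frac12\cdot\frac82=2$. Hence, for $0\leq j\leq m$, the nodes of this payment in state $\pi_c$ with $h=2^{-j}$ have total weight $2^{-k-j}$. Its leaves thus have total weight $2^{-k-1}$, and the whole payment has weight at most $4\cdot2^{-k}$. The main path has weight $2$.
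\end{proof}

\section{Correlations and analytic sets}\label{MainSec}

We can now combine the three translations.

\begin{thm}\label{MainThm}
Let $\A\subseteq[0,1]$ be a $\Sigma^1_1$ set. There is a scenario and a finite system $\mathcal E_r$ of linear equations on tables, with coefficients in $\mathbb Q[r]$, such that for all $r\in[0,1]$:
\begin{enumerate}[(1)]
\item $r\in\A$ iff $\mathcal E_r$ has a solution in $\Cqs$;
\item if $r\in\A$ is rational, then $\mathcal E_r$ has a rational solution in $\Cqs$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\Gamma=\{0,1\}^2$. A word $(a_1,b_1)(a_2,b_2)\ldots$ in $\Gamma^\omega$ denotes the pair of reals $\bar a=\sum a_k2^{-k}$ and $\bar b=\sum b_k2^{-k}$. The words with $\bar a\in\A$ and $\bar b=\bar a^2$ form a $\Sigma^1_1$ set. Lemma~\ref{CounterLem} gives a counter machine for this set. From it we obtain in turn a branching machine, a specification and a scenario.

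Write $g(s)=\ex{G_s\otimes1}$. The system $\mathcal E_r$ consists of the equations of Proposition~\ref{SpecProp}, together with:
\begin{equation}\label{MomentEq}
2\sum_{a,b}g(\ell_{(a,b)})=g(s_0),\qquad
2\sum_{a,b}a\,g(\ell_{(a,b)})=r\,g(s_0),\qquad
2\sum_{a,b}b\,g(\ell_{(a,b)})=r^2g(s_0).
\end{equation}
All equations are homogeneous, so tables may be normalised afterwards.

For~(1), first let $r\in\A$. There is a recurring computation whose word denotes $(r,r^2)$. By Lemmas~\ref{RunLem} and~\ref{PayLem} the table of its run solves $\mathcal E_r$.

Conversely, let a table solve $\mathcal E_r$. Proposition~\ref{SpecProp} and Lemma~\ref{ForestLem} give runs and numbers $\lambda_i>0$ with $g(s)=\sum_i\lambda_iw_i(s)$. As $w_i(s_0)=1$, we may rescale so that $g(s_0)=\sum_i\lambda_i=1$. By Lemma~\ref{PayLem}, the first equation in~(\ref{MomentEq}) forces every one of these runs to be recurring. The word of the $i$-th run therefore denotes a pair $(r_i,r_i^2)$ with $r_i\in\A$. The other two equations say that $\sum\lambda_ir_i=r$ and $\sum\lambda_ir_i^2=r^2$. Hence $\sum\lambda_i(r_i-r)^2=0$, and $r=r_i\in\A$.

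For~(2), fix a word $c_1c_2\ldots$ denoting $(r,r^2)$. It is eventually periodic. Let $K$ be the convex cone generated by the tables of the runs that emit this word, and let $V$ be its linear span. The non-zero elements of $K$ are tables solving $\mathcal E_r$, and $K$ has non-empty interior in $V$. It thus suffices to show that $V$ is spanned by rational vectors. This follows if the table $t$ of each such run is a limit of rational vectors in $V$.

Let $n\geq1$, and suppose that $k_0$ letters are emitted in the first $n$ steps of the computation. After these steps insert $L$ loops of two skips. This gives another run with the same word, and so a table $t_{n,L}\in V$. We let $L\to\infty$ in~(\ref{TableEq}), treating four groups of nodes separately.
\begin{enumerate}[$\bullet$]
\item The first $n$ main nodes and the first $k_0$ payments make a finite, rational contribution that does not depend on $L$.
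\item Along the inserted loops the types are eventually alternating, the weight and $h$ are halved at each step, and the other registers are eventually constant. The contribution tends to a finite sum of rational geometric series, which is rational.
\item The later main nodes have total weight tending to $0$.
\item Consider the $k$-th payment, for $k>k_0$. It starts with $h=2^{-m}$ where $m\to\infty$. Its nodes in state $\pi_{c_k}$ with $h=2^{-j}$ have total weight $2^{-k-j}$. For $j<m$ this weight is divided equally over the eight incoming branches. So the contribution of the payment tends to $2^{-k}\Theta_{c_k}$, where $\Theta_c$ is a finite sum of rational geometric series that depends only on $c$.
\end{enumerate}
The polynomials $\Phi$ are bounded on the cube, and the $k$-th payment has weight at most $4\cdot2^{-k}$. By dominated convergence, the last group contributes $\sum_{k>k_0}2^{-k}\Theta_{c_k}$ in the limit. This is rational, since the word is eventually periodic.

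Hence $t_n=\lim_Lt_{n,L}$ is a rational vector in $V$. The tables $t$ and $t_{n,L}$ differ only through nodes of total weight $O(2^{-n}+2^{-k_0})$, uniformly in $L$. As $k_0\to\infty$ with $n$, we get $t_n\to t$.
\end{proof}

The next result uses the theorem of Arsenin and Kunugui~\cite[Theorem~18.18]{Kechris}: if $B\subseteq U\times W$ is a Borel set in a product of Polish spaces, and all its sections $B_u\subseteq W$ are $\sigma$-compact, then its projection to $U$ is Borel.

\begin{cor}\label{MainCor}
There are $n_0,m_0$ such that the following hold for each $n\geq n_0$ and $m\geq m_0$.
\begin{enumerate}[(1)]
\item The set $\Cqs(n,m)$ is not Borel.
\item It is $\Sigma^1_1$-complete to decide whether a given finite system of rational linear equations has a solution in $\Cqs(n,m)$.
\item The set of rational points of $\Cqs(n,m)$ is not hyperarithmetical.
\end{enumerate}
\end{cor}

\begin{proof}
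Choose a $\Sigma^1_1$-complete set $I\subseteq\mathbb N$, and a $\Sigma^1_1$ set of irrationals in $[0,1]$ that is not Borel, such as a set of codes of ill-founded trees. Let $\A$ be the union of the latter set with $\{2^{-i}\mid i\in I\}$, and apply Theorem~\ref{MainThm}. We may enlarge the scenario to any larger size $(n,m)$. To do so, add equations saying that the new answers have probability zero and that the new questions always get one fixed answer.

For~(1), suppose $\Cqs(n,m)$ is Borel. Then so is the set of pairs $(r,p)$ where $p\in\Cqs(n,m)$ solves $\mathcal E_r$. Its sections over each $r$ are convex. Project away the coordinates of $p$ one at a time. Each projection preserves the convexity of these sections. At each stage the fibres are therefore intervals, which are $\sigma$-compact, and so the image is again Borel. The final image is $\A$, which is not Borel.

For~(2), hardness holds because $i\in I$ iff $\mathcal E_{2^{-i}}$ has a solution in $\Cqs(n,m)$. For the upper bound, each strategy can be restricted to separable invariant subspaces, and then padded, so that $H_A=H_B=\ell^2$. Being a strategy on $\ell^2$ whose table solves the given equations is an arithmetical condition on the matrix entries.

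For~(3), we have $i\in I$ iff some rational point of $\Cqs(n,m)$ solves $\mathcal E_{2^{-i}}$. If these points formed a hyperarithmetical set, then $I$ would be hyperarithmetical.
\end{proof}

\section{Tensors and dagger kernels}\label{EqSec}

We now turn from probabilities to equations. The endomaps of an object in a dagger kernel category form a Foulis semigroup, with the operation $\sai{s}=\ker(s)\circ\ker(s)^\dag$, see~\cite{Jacobs}. In $\Hilb$ this is the projection onto the kernel of $s$.

We use terms of three sorts, for the endomaps of $H$, $K$ and $H\otimes K$. They are built from variables of the first two sorts by means of $0$, $1$, composition, $\dag$, $+$, $-$, $\sai{-}$ and $\otimes$. An equation or implication is \emph{valid} if it holds for all Hilbert spaces and all values of the variables. The first observation is that the tensor turns implications into equations.

\begin{lem}\label{DeductionLem}
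Let $h_1,\ldots,h_m,t$ be terms for endomaps of $H$, in variables $a_1,\ldots,a_n$. Take new variables $b_j,b'_j$ for endomaps of $K$, and let $f$ range over the terms
$$h_i\otimes1,\qquad a_j\otimes1-1\otimes b_j,\qquad a_j^\dag\otimes1-1\otimes b'_j.$$
The implication $h_1=\cdots=h_m=0\Rightarrow t=0$ is valid iff the equation $(t\otimes1)\circ\sai{\sum_ff^\dag f}=0$ is valid.
\end{lem}

\begin{proof}
The equation says that $(t\otimes1)\psi=0$ whenever $f\psi=0$ for all $f$.

Assume the implication, and take such a $\psi$. By Lemma~\ref{SupportLem} its support $H_0$ is invariant under all $a_j$ and $a_j^\dag$. All operations, including $\sai{-}$, then commute with restriction to $H_0$. The $h_i$ vanish on $H_0$, hence so does $t$. This gives $(t\otimes1)\psi=0$.

Conversely, suppose that all $h_i=0$, but $t\xi\neq0$ for some $\xi\in H$. Let $K$ have an orthonormal basis $\delta_w$, indexed by the words $w$ in the $2n$ letters $a_j,a_j^\dag$. For small $\varepsilon>0$ the sum
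$$\textstyle\psi=\sum_w\varepsilon^{|w|}\,w\xi\otimes\delta_w$$
converges. Let $b_j$ send $\delta_{a_jw}$ to $\varepsilon^{-1}\delta_w$ and the other basis vectors to $0$. Define $b'_j$ likewise for the letter $a_j^\dag$. Then $f\psi=0$ for all $f$. But $(t\otimes1)\psi\neq0$, as one sees at the empty word.
\end{proof}

\begin{thm}\label{EqThm}
The set of valid equations is $\Pi^1_1$-hard.
\end{thm}

\begin{proof}
By Lemmas~\ref{CounterLem} and~\ref{DeductionLem} it suffices to compute, from a counter machine, an implication that is valid iff the machine has no recurring computation. For an instruction $\omega$ let $M_\omega$ be the matrix of its main branch in Section~\ref{PaySubsec}, and let $x^0$ be the initial vector used there.

We take variables $G_\omega,v_\omega$ for each instruction and $x_j,y_j$ for each register. Write $G_s$ as before, and let $W$ be the sum of the $v_\omega$ for the instructions that do not emit. The hypotheses are as follows, with denominators cleared.
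\begin{enumerate}[$\bullet$]
\item The $G_\omega$ are self-adjoint idempotents with sum $1$.
\item $v_\omega^\dag v_\omega=G_\omega$, $\ v_\omega^\dag v_{\omega'}=0$ for $\omega\neq\omega'$, and $G_sv_\omega=v_\omega$ for the target $s$ of $\omega$.
\item $x_j^\dag=x_j$ and $1-x_j^2=y_j^\dag y_j$.
\item $x_jG_{s_0}=x^0_jG_{s_0}$ and $x_jv_\omega=v_\omega\sum_i(M_\omega)_{ji}x_i$.
\item $\sai{2W^\dag-1}=0$.
\end{enumerate}
The conclusion is $G_{s_0}=0$.

Given a recurring computation, take $H=\ell^2(\mathbb N)$. Let $G_\omega$ project onto the times at which $\omega$ is executed, and let $v_\omega$ move these one step forward. Let $x_j$ be diagonal, with the register values as entries, and put $y_j=(1-x_j^2)^{1/2}$. Since letters are emitted infinitely often, $W$ is a direct sum of nilpotent finite blocks. So $2W^\dag-1$ is injective. All hypotheses hold, and $G_{s_0}\neq0$.

Conversely, assume the hypotheses and take a non-zero $\xi_0\in G_{s_0}H$. If $v_{\omega_n}\cdots v_{\omega_1}\xi_0\neq0$, then $\omega_1,\ldots,\omega_n$ is a finite computation. Indeed, the states match, and each intermediate vector is a joint eigenvector of the $x_j$, whose eigenvalue is the register vector and lies in the cube.

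Let $\xi$ be such a non-zero vector, with $n=0$ or with $\omega_n$ emitting. Then $W^\dag\xi=0$. We claim that $v_\omega W^k\xi\neq0$ for some $k\geq0$ and some emitting $\omega$. Otherwise $W^\dag W^{k+1}\xi=W^k\xi$ for all $k$. The vector $\eta=\sum_k2^{-k}W^k\xi$ then satisfies $2W^\dag\eta=\eta$ and $\langle\xi,\eta\rangle=\|\xi\|^2\neq0$, contradicting the last hypothesis.

Expanding $W^k$, we see that the computation extends to one that emits a further letter and still has a non-zero vector. Repeating this yields a recurring computation.
\end{proof}

The consequences of a recursively enumerable first-order theory are recursively enumerable. Hence no such theory, for instance of dagger kernel categories with tensors and biproducts, proves exactly the equations of $\Hilb$. This contrasts with the characterisation of $\Hilb$ in~\cite{HK}, which has an infinitary axiom about directed colimits.

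\section{Conclusions}\label{ConclSec}

A logic of compound systems is usually sought by adding a tensor to an algebraic or categorical description of single systems. This paper shows that an effective calculus obtained in this way, if sound for Hilbert spaces, must miss true equations in the language of Section~\ref{EqSec}. It must also fail to refute some impossible linear constraints on joint probabilities, already for a fixed finite set of measurements. The set of tensor product correlations is analytic by its definition, and it has no Borel description.

Three questions remain.
\begin{enumerate}[$\bullet$]
\item The numbers $n_0,m_0$ in Corollary~\ref{MainCor} come from a universal machine, and have not been estimated. What is the smallest scenario in which $\Cqs$ is not Borel?
\item We have shown that the set of rational points of $\Cqs$ is not hyperarithmetical, by a reduction that searches through rational points. We have not shown that it is $\Sigma^1_1$-complete under many-one reductions.
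\item Theorem~\ref{EqThm} uses sums and differences of maps. Does it remain true for terms built from the orthomodular lattice operations and $\otimes$ alone?
\end{enumerate}

\end{document}
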